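\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\parskip=\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Decay of correlations for nonlinear waves]{DECAY OF CORRELATIONS FOR NONLINEAR WAVES\\ IN THERMAL EQUILIBRIUM ON THE LINE\\ \ \\ D\'ECROISSANCE DES CORR\'ELATIONS POUR LES ONDES NON LIN\'EAIRES \`A L'\'EQUILIBRE SUR LA DROITE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove quantitative decay of time correlations for the Gibbs measure evolution of the nonlinear wave equation on $\R$. The results hold at every temperature, for a class of potentials containing all defocusing powers, and use neither integrability nor a small parameter. Smooth observables of spatial frequency above $\kappa$ decorrelate in mean square at the rate $t^{-1/2+O(1/\kappa)}$. The flow is mixing outside a set of times whose measure in $[-T,T]$ is $T^{o(1)}$.
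\end{abstract}

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
Nous obtenons des bornes sur les corr\'elations temporelles de l'\'equation des ondes non lin\'eaire sur $\R$ sous la mesure de Gibbs, sans hypoth\`ese d'int\'egrabilit\'e ni de petitesse. Le flot est m\'elangeant hors d'un ensemble de temps dont la mesure dans $[-T,T]$ est $T^{o(1)}$.
\end{abstract}

\section*{Version fran\c caise abr\'eg\'ee}

Soit $u$ la solution de $(\partial_t^2-\partial_x^2)u+\nabla V(u)=0$ sur la droite dont la donn\'ee initiale suit la mesure de Gibbs, le potentiel $V$ \'etant confinant. Si $f$ est une observable r\'eguli\`ere de fr\'equence spatiale sup\'erieure \`a $\kappa>0$, sa fonction de corr\'elation $c_f$ v\'erifie, pour tout entier $n\geq1$,
$$
\int_{-T}^T|c_f(t)|^{2n}dt\lesssim T^{C/(\kappa\sqrt n)}.
$$
Il en r\'esulte le m\'elange hors d'un ensemble de temps de dimension nulle. La preuve \'etudie l'effet d'une transformation de Lorentz sur les corr\'elations, au moyen d'un processus de Markov d\'efini sur les caract\'eristiques.

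\section{The equation and the Gibbs measure}

We study the equation
\begin{equation}\label{nlw}
(\partial_t^2-\partial_x^2)u+\nabla V(u)=0,\qquad u:\R\times\R\to\R^d.
\end{equation}
The potential $V$ is of class $C^2$ and satisfies, for some $c,\gamma,C,N>0$,
\begin{equation}\label{hyp}
V(z)\geq c|z|^\gamma-C,\qquad |V(z)|+|\nabla V(z)|+|\nabla^2V(z)|\leq C(1+|z|)^N.
\end{equation}
This allows the nonlinearity $|u|^\alpha u$ for every $\alpha>0$, real or complex, with a mass term of either sign. If $w$ solves the radial wave equation of \cite{BB1} on the three-dimensional ball, then $u=rw$ solves $(\partial_t^2-\partial_r^2)u+r^{-\alpha}|u|^\alpha u=0$. Equation \eqref{nlw} is the translation invariant version of that model.

The Gibbs measure is formally
$$
\mu(du\,du_t)=\exp\Big(-\int_\R\tfrac12|u_t|^2+\tfrac12|u_x|^2+V(u)\,dx\Big)du\,du_t .
$$
An inverse temperature $\beta$ is reduced to this case by replacing $u$ with $\sqrt\beta u$ and $V$ with $\beta V(\cdot/\sqrt\beta)$.

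The operator $-\frac12\Delta+V$ on $L^2(\R^d)$ has discrete spectrum. Its lowest eigenvalue is simple, with a positive, exponentially decaying, normalized eigenfunction $\psi$ (see \cite{RS}). We add a constant to $V$ to make this eigenvalue zero. Then
\begin{equation}\label{ric}
\zeta=\nabla\log\psi\quad\text{satisfies}\quad |\zeta|^2+\dv\zeta=2V .
\end{equation}
Let $(X(y))_{y\in\R}$ be the stationary diffusion $dX=\zeta(X)dy+dB$, with one-point law $\psi^2dz$. It is reversible, and its law on $C([0,R];\R^d)$ is
\begin{equation}\label{pi}
\pi(dY)=\psi(Y(0))\,\psi(Y(R))\,e^{-\int_0^RV(Y)dy}\;dY(0)\,d\mathbb W ,
\end{equation}
where $\mathbb W$ is Wiener measure for $Y-Y(0)$. By the spectral gap,
\begin{equation}\label{var}
\operatorname{Var}\int_0^R\varphi(X(y))\,dy\leq CR\,\|\varphi\|^2_{L^2(\psi^2)}.
\end{equation}
By definition, under $\mu$ the position $u(0,\cdot)$ is $X$ and the velocity $u_t(0,\cdot)$ is an independent white noise. We set
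$$
K^2=1+\int|\Delta V|\,\psi^2dz .
$$

For $\mu$-almost all data, \eqref{nlw} has a unique global continuous solution, and the flow preserves $\mu$. This goes back to McKean and Vaninsky \cite{MV}; a proof under \eqref{hyp} is contained in Lemma \ref{field}. We may therefore regard elements of $L^2=L^2(\mu)$ as functionals of the space-time field $u$. Translations act unitarily on them:
$$
(\tau_{t,x}f)(u)=f\big(u(\cdot+t,\cdot+x)\big),\qquad \tau_{t,x}=e^{i(tH+xP)} .
$$
We write $\tau_t=\tau_{t,0}$ and $\partial_xf=iPf$. Since $\mu$ is ergodic under spatial translations, the kernel of $P$ consists of the constants. The correlation function $c_f$ and the spectral measure $\nu_f$ of $f$ are defined by
$$
c_f(t)=\E[\tau_tf\cdot\bar f\,]=\int e^{it\omega}\,\nu_f(d\omega).
$$

Let $\cA$ be the linear span of the observables
\begin{equation}\label{obs}
\int\rho(z_1,\dots,z_m)\exp\Big(i\sum_{j=1}^m\theta_j\cdot u(z_j)\Big)dz_1\cdots dz_m ,
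\end{equation}
where $z_j\in\R^2$, $\theta_j\in\R^d$ and $\rho$ is a Schwartz function. This space is dense in $L^2$. It is preserved by $\chi(P)$ for $\chi\in C_c^\infty(\R)$, since this operator only convolves $\rho$ with a Schwartz function in one direction.

For $\kappa>0$, let $\cA^\pm_\kappa$ consist of those $f\in\cA$ whose spectrum with respect to $P$ is a compact subset of $\{\pm k>\kappa\}$. Then $\cA_\kappa^\pm$ is dense in the range of $1_{\pm P>\kappa}$. Together, these spaces span a dense subspace of the functions of mean zero.

\section{Statement of the main results}

The works \cite{B1,BT,BB1,BB2} construct a dynamics on the support of the Gibbs measure in finite volume, and \cite{MV,B2,X,BS} do so in infinite volume. They use invariance to bound the solution. Invariance does not say whether the system forgets its initial state, or how fast, and this is the question we address.

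Ergodicity of \eqref{nlw} on the line was conjectured by McKean and Vaninsky.\begin{itemize}
\item McKean \cite{M} proved it for the sinh-Gordon equation, using complete integrability.
\item Killip, Murphy and Visan \cite{KMV} conjectured mixing for KdV with white noise data. A proof is given in the recent preprint \cite{KdV}. This equation is also integrable.
\item For general quantum lattice systems, ergodicity is known along almost every ray in space-time \cite{AD}. Such a statement gives no information on the time axis itself.
\end{itemize}

Our results are quantitative, and they apply to every $V$ satisfying \eqref{hyp}. Below, $C_*$ is an absolute constant.

\begin{theorem}[Decay of correlations]\label{T1}
Let $\kappa>0$ and $f\in\cA_\kappa^\pm$. For every integer $n\geq1$ there is $C=C(V,f,\kappa,n)$ such that
\begin{equation}\label{main}
\int_{-T}^T|c_f(t)|^{2n}dt\leq C\,T^{\frac{C_*K}{\kappa\sqrt n}}\qquad(T\geq1).
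\end{equation}
\end{theorem}

For $n=1$ and large $\kappa$, this says that $c_f(t)$ is $O(t^{-1/2+O(1/\kappa)})$ in mean square. The exponent $\frac12$ is the rate of linear Klein--Gordon dispersion. Taking $n$ large reaches all frequencies and gives the next result.

\begin{theorem}[Mixing off a set of dimension zero]\label{T2}
There is a set $J\subset\R$ with $|J\cap[-T,T]|\leq C_\eps T^\eps$ for all $\eps>0$ and $T\geq 1$, such that for all $f,g\in L^2$
\begin{equation}\label{mix}
\lim_{|t|\to\infty,\ t\notin J}\E[\tau_tf\cdot g]=\E f\;\E g .
\end{equation}
Moreover, if $\E f=0$, then $\nu_f$ vanishes on every Borel set of Hausdorff dimension zero.
\end{theorem}

For comparison, weak mixing amounts to \eqref{mix} with $|J\cap[-T,T]|=o(T)$, and it already implies ergodicity. For bounded $f$, \eqref{mix} extends to $g\in L^1$. Thus every initial law that is absolutely continuous with respect to $\mu$ returns to equilibrium along the times $t\notin J$.

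The last statement excludes no times.

\begin{theorem}[All large times]\label{T3}
If $f\in L^2$ and $f=1_{|P|>\kappa}f$, then
\begin{equation}\label{all}
\limsup_{|t|\to\infty}|c_f(t)|\leq\vartheta(\kappa)\|f\|_2^2,\qquad
\vartheta(\kappa)=\inf_{n\geq1}\Big(\frac{C_*K}{\kappa\sqrt n}\Big)^{1/n}<1 .
\end{equation}
In particular the flow is mildly mixing: if $\tau_{t_j}f\to f$ in $L^2$ for some $|t_j|\to\infty$, then $f$ is constant.
\end{theorem}

These results fall short of mixing in the usual sense, since we do not show that $J$ can be taken empty. They also leave open the long-time behavior on a bounded domain.

\section{Proofs}

Differentiating a correlation at time $t$ along the Lorentz boost produces a factor $t\partial_x$. The boost also changes the temperatures of the left- and right-moving radiation. This is a singular change of measure, and the derivative of the flow may grow exponentially, so neither can be estimated directly. The main point is that the response to this change is controlled by the quadratic variation of two martingales, one running forward in time and the other backward.

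The use of a continuous symmetry is in the spirit of Mermin and Wagner \cite{MW}. The boost plays the part of the conjugate operator in Mourre's method \cite{Mo}. Lemmas \ref{dual} and \ref{field} express a property of Burke type (compare \cite{OY}). Null coordinates were used for waves with Brownian data in \cite{BLS}.

\subsection{The field along characteristics}

Put $a=\frac{t+x}2$ and $b=\frac{t-x}2$, so that \eqref{nlw} reads $\partial_a\partial_bu=-\nabla V(u)$.

Call $V$ \emph{regular} if $V(z)-\frac12|z|^2$ is the sum of a constant and a function $V_1\in C_c^\infty$. In that case all derivatives of $\zeta$ of order at least one are bounded. Indeed, by the Feynman--Kac formula, $\psi(z)e^{|z|^2/2}$ is the limit as $s\to\infty$ of constant multiples of
$$
\E\exp\Big(-\int_0^sV_1(e^{-r}z+\xi_r)dr\Big),
$$
where $\xi$ is an Ornstein--Uhlenbeck process started at $0$. The $z$-derivatives of the logarithm of this expression are bounded uniformly in $s$.

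Let $V$ be regular. For $p,q>0$, let $u^{p,q}$ be the solution in the quadrant $a,b\geq0$ with characteristic data
$$
u^{p,q}(a,0)=X(pa),\qquad u^{p,q}(0,b)=X(-qb).
$$
It exists and is unique because $\nabla V$ is Lipschitz. Write $u=u^{1,1}$. Its law is symmetric under $a\leftrightarrow b$, and Lorentz invariance of the equation gives
\begin{equation}\label{lor}
u^{p,1/p}(a,b)=u(pa,b/p).
\end{equation}

Fix $R\geq1$ and let $Y_a=u(a,\cdot)\in C([0,R];\R^d)$. Then $Y_0$ has law $\pi$, and
\begin{equation}\label{sde}
dY_a(y)=dB_a+\Big(\zeta(Y_a(0))-\int_0^y\nabla V(Y_a(y'))dy'\Big)da ,
\end{equation}
with $B$ independent of $Y_0$. Hence $Y$ is a Markov process.

Let $\cC$ be the algebra of smooth functions on $C([0,R];\R^d)$ which, with all their Fr\'echet derivatives, grow at most polynomially. The derivatives of the flow of \eqref{sde} with respect to $Y_0$ obey deterministic bounds. So the semigroup of $Y$ preserves $\cC$.

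For $F\in\cC$, let $\partial F(Y)=\nabla_zF(Y+z)|_{z=0}$ be the gradient along constant shifts. We use the notation
$$
\zeta_y=\zeta(Y(y)),\qquad Z=\int_0^R\nabla V(Y)dy,\qquad A=Z-\zeta_0-\zeta_R .
$$
The generator of \eqref{sde} on $\cC$ is $\cL=S-\cD$, where
$$
S=\tfrac12\,\partial\cdot\partial+\zeta_0\cdot\partial
$$
and $\cD$ is the derivative in the direction $y\mapsto\int_0^y\nabla V(Y)$. Let $\cL'$ be the image of $\cL$ under the reflection $y\mapsto R-y$.

\begin{lemma}\label{dual}
The measure $\pi$ is invariant for \eqref{sde}, and the time-reversed process has generator $\cL'$. Consequently the law of $u$ on a rectangle $[0,R']\times[0,R]$ is invariant under the half-turn of the rectangle.
\end{lemma}

\begin{proof}
Integration by parts in $Y(0)$ in \eqref{pi} gives $\int\partial F\,d\pi=\int AF\,d\pi$. Therefore
\begin{equation}\label{ibp}
\int G\,SF\,d\pi=\frac12\int\big((A+2\zeta_0)G-\partial G\big)\cdot\partial F\,d\pi .
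\end{equation}
Take $G=1$, integrate by parts once more, and use \eqref{ric}. This gives $\int SF\,d\pi=\int\sigma F\,d\pi$, with
\begin{equation}\label{sigma}
\sigma=\tfrac12|Z|^2-Z\cdot\zeta_R-\tfrac12\int_0^R\Delta V(Y)dy+V(Y(R))-V(Y(0)).
\end{equation}

The direction defining $\cD$ is an adapted Cameron--Martin vector field. Along it, the logarithmic derivative of the density in \eqref{pi} is $Z\cdot\zeta_R-\frac12|Z|^2$. Integration by parts on Wiener space gives
$$
\int\cD F\,d\pi=\int F\Big(\int_0^R\nabla V(Y)\cdot dY-Z\cdot\zeta_R+\tfrac12|Z|^2\Big)d\pi .
$$
By It\^o's formula the bracket equals $\sigma$. Hence $\int\cL F\,d\pi=0$ for all $F\in\cC$.

The operator $S_0=\frac12(\partial-A)\cdot\partial$ is symmetric in $L^2(\pi)$ and is unchanged by the reflection. The difference $\cL-S_0$ is the derivative in the direction
$$
y\mapsto\tfrac12(\zeta_0-\zeta_R)+\tfrac12\int_y^R\nabla V(Y)-\tfrac12\int_0^y\nabla V(Y).
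$$
It is a derivation whose range has integral zero, so it is antisymmetric. It also changes sign under the reflection. Thus $\int G\,\cL F\,d\pi=\int F\,\cL'G\,d\pi$.

Differentiating $\int e^{(s-r)\cL'}G\cdot e^{r\cL}F\,d\pi$ in $r$ now shows that the two semigroups are adjoint. The lemma follows.
\end{proof}

\begin{lemma}\label{field}
Let $V$ satisfy \eqref{hyp}. For $\mu$-almost all data, \eqref{nlw} has a unique continuous solution on $\R^2$. Its law is invariant under space-time translations. Moreover:
\begin{itemize}
\item[(i)] If $V$ is regular, the restriction of this solution to the quadrant has the law of $u^{1,1}$.
\item[(ii)] In general there are regular potentials $V^{(j)}$ whose solutions converge in law, locally uniformly, to that of $V$, and whose constants $K^{(j)}$ tend to $K$. Along this sequence, the constant in \eqref{var} and the $L^2(\psi^2)$-norms of $V$, $\Delta V$ and $\zeta$ remain bounded.
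\end{itemize}
\end{lemma}

\begin{proof}
A \emph{staircase} is a path made of segments on which either $a$ increases with $b$ fixed, or $b$ decreases with $a$ fixed. We parametrize it by $x=a-b$.

\emph{Regular potentials.} We claim that along any staircase in the quadrant, $u$ has the law of $X$. This is true for the boundary of the quadrant. Suppose it holds for a staircase containing the left and bottom sides of a rectangle. The values on these two sides determine $u$ in the rectangle. By Lemma \ref{dual}, $u$ has the law of $X$ along the top and right sides.

Both pairs of sides have the same endpoints. Given the values at these endpoints, the rest of the staircase is independent of the rectangle, by the Markov property of $X$. So the claim holds for the staircase in which the first pair of sides is replaced by the second. Finitely many such moves reach any bounded staircase.

In particular, the law of $u$ is invariant under translations of the quadrant into itself. It therefore extends to the law of a stationary solution on $\R^2$.

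\emph{General potentials.} Mollify $V$ and join it to $\frac12|z|^2$ by a cutoff in the region $j\leq|z|\leq2j$. This gives regular $V^{(j)}\to V$ in $C^2_{\rm loc}$ which satisfy \eqref{hyp} uniformly. By uniform confinement, the lowest two eigenvalues converge, and $\psi^{(j)}\to\psi$ locally uniformly with uniform exponential decay. Together with $\int|\zeta|^2\psi^2=-2\int V\psi^2$, this gives the bounds in (ii) and $K^{(j)}\to K$. The measures \eqref{pi} converge as well.

Along characteristics the $j$-th field is the diffusion $X^{(j)}$. By reversibility, an increment of $X^{(j)}$ is half the difference of a forward and a backward Brownian increment. Kolmogorov's criterion therefore gives tightness. Any limit is a continuous stationary solution of \eqref{nlw} which has the law of $X$ along staircases.

\emph{The Cauchy data.} Write such a solution as $u=h_1(a)+h_2(b)+v$, with $h_1,h_2$ continuous and $v\in C^1$. Take a staircase of mesh $\ell$ along $t=0$. Let $e_\ell(x)$ be $1$ on its $a$-steps and $-1$ on its $b$-steps. As $\ell\to0$, the values of $u$ along the staircase tend to $u(0,\cdot)$, and
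$$
\int_0^xe_\ell\,du\to h_1(\tfrac x2)-h_1(0)-h_2(-\tfrac x2)+h_2(0)+\int_0^xv_t(0,x')dx' .
$$
The right side is the primitive of the distribution $u_t(0,\cdot)$.

On the other hand, $e_\ell^2=1$ and $e_\ell\to0$ weakly. Hence $(X,\int e_\ell\,dX)$ converges in law to $X$ together with an independent Brownian motion. So the Cauchy data have law $\mu$.

Continuous solutions are determined by their Cauchy data, by d'Alembert's formula and Gronwall's inequality. This identifies the limit and completes the proof.
\end{proof}

\subsection{The response to a boost}

In this subsection $V$ is regular. Constants $C$ depend on $V$ only through the quantities listed in Lemma \ref{field}(ii).

A \emph{monomial} is a functional $\Phi=\exp(i\sum\theta_j\cdot u(z_j))$ whose points $z_j$ lie in the box $0<a,b<R$. We write $\Phi=\Phi_{\leq r}\Phi_{>r}$, according to the $a$-coordinates of the points. A \emph{polynomial} is an integral of monomials, with a bounded number of points and finitely many values of $\theta_j$, against a finite complex measure.

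Suppose a polynomial $\Phi$ is located entirely in $a\leq r$ or entirely in $a\geq r$. We then set
$$
[\Phi]_r(Y)=\E[\Phi\mid Y_r=Y].
$$
This function is computed with $e^{s\cL'}$ in the first case and with $e^{s\cL}$ in the second, and it belongs to $\cC$. For $\Phi^-$ located in $a\leq r$ and $\Phi^+$ located in $a\geq r$, put
$$
Q_r(\Phi^-,\Phi^+)=\int[\Phi^-]_r\;S[\Phi^+]_r\,d\pi .
$$

The data $X(pa)$ can be realized as the solution of $dX=p\,\zeta(X)\,da+\sqrt p\,dB$, and likewise for $q$. These solutions depend smoothly on $p$ and $q$, so $\E\Phi(u^{p,q})$ is a $C^1$ function of $(p,q)$. The field $u^{p,1}$ corresponds to the generator $\cL+(p-1)S$, with the same initial law $\pi$. Applying Duhamel's formula between consecutive points of a monomial, we obtain
\begin{equation}\label{resp}
\mathcal R(\Phi):=\partial_p\E\Phi(u^{p,1})\big|_{p=1}=\int_0^RQ_r(\Phi_{\leq r},\Phi_{>r})\,dr .
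\end{equation}

\begin{lemma}\label{est}
Let $\Phi^-$ and $\Phi^+$ be polynomials located in $a\leq r_-$ and $a\geq r_+$ respectively.
\begin{itemize}
\item[(i)] For $r_-\leq r\leq r_+$,
$$
|Q_r(\Phi^-,\Phi^+)|\leq\Big(K\sqrt R\,\|\Phi^-\|_2+2\|\partial[\Phi^-]_r\|_2+C\|\Phi^-\|_\infty\Big)\|\partial[\Phi^+]_r\|_2 .
$$
\item[(ii)] We have
$$
\int_0^{r_+}\|\partial[\Phi^+]_r\|_2^2\,dr\leq\|\Phi^+\|_2^2,\qquad
\int_{r_-}^R\|\partial[\Phi^-]_r\|_2^2\,dr\leq\|\Phi^-\|_2^2 .
$$
\item[(iii)] We have
$$
\Big|\int_0^{r_+}Q_r(1,\Phi^+)\,dr\Big|\leq C\sqrt R\,\|\Phi^+\|_2 .
$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $G=[\Phi^-]_r$. Integration by parts gives
$$
\|AG\|_2^2=\int\partial\cdot(A|G|^2)\,d\pi\leq\int|G|^2\,\partial\cdot A\,d\pi+2\|AG\|_2\|\partial G\|_2 .
$$
Here
$$
\partial\cdot A=\Gamma-\dv\zeta(Y(0))-\dv\zeta(Y(R)),\qquad \Gamma=\int_0^R\Delta V(Y)dy .
$$
The two boundary terms are bounded in $L^1(\pi)$, by \eqref{ric}. Since $\E\Gamma\leq K^2R$, \eqref{var} gives
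$$
\E(\Gamma-2K^2R)_+\leq\frac{\operatorname{Var}\Gamma}{K^2R}\leq C.
$$
Hence
$$
\|AG\|_2\leq K\sqrt{2R}\,\|G\|_2+2\|\partial G\|_2+C\|G\|_\infty .
$$
Also $\|\zeta_0G\|_2\leq C\|G\|_\infty$. Now use \eqref{ibp}.

(ii) Let $\cF_r$ be the filtration of $Y$. For $r\leq r_+$, It\^o's formula gives
\begin{equation}\label{mart}
\E[\Phi^+|\cF_r]-\E[\Phi^+|\cF_0]=\int_0^r\partial[\Phi^+]_{r'}(Y_{r'})\cdot dB_{r'} .
\end{equation}
The first bound follows from the It\^o isometry. By Lemma \ref{dual}, the second is the same statement for the reversed process.

(iii) Let $I(Y)=\int_0^RV(Y)dy$. Then $\cL'I=\frac12\Gamma+\zeta_R\cdot Z-\frac12|Z|^2$. So \eqref{sigma} reads
$$
\sigma=-\cL'I+V(Y(R))-V(Y(0)).
$$
We have $Q_r(1,\Phi^+)=\int\sigma[\Phi^+]_rd\pi$ and $\frac d{dr}\int I[\Phi^+]_rd\pi=-\int(\cL'I)[\Phi^+]_rd\pi$. The integral in (iii) therefore equals
$$
\E\Big[\Phi^+\Big(I(Y_{r_+})-I(Y_0)+\int_0^{r_+}\big(V(u(r,R))-V(u(r,0))\big)dr\Big)\Big].
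$$
Each of the four terms in the inner bracket is an integral of $V(X)$ over an interval of length at most $R$. Their means cancel in pairs, and \eqref{var} applies.
\end{proof}

If $0\leq r_+-r_-\leq\ell$ with $\ell\geq1$, then (i) and (ii) give
\begin{equation}\label{gap}
\int_{r_-}^{r_+}|Q_r(\Phi^-,\Phi^+)|\,dr\leq\Big(3K\sqrt{R\ell}\,\|\Phi^-\|_2+C\sqrt\ell\,\|\Phi^-\|_\infty\Big)\|\Phi^+\|_2 .
\end{equation}

\subsection{The basic inequality}

For $f\in L^2$, define
$$
\cN_f=\cN_f(T)=\sup_{\omega\in\R,\ 0\leq T'\leq T}\Big\|\int_0^{T'}e^{-i\omega s}\tau_sf\,ds\Big\|_2 .
$$
From now on $C_0$ denotes an absolute constant, which may change from line to line. In particular it does not depend on $d$ or on the observables.

\begin{proposition}\label{key}
Let $V$ satisfy \eqref{hyp}, let $f,g\in\cA$, and put $\Psi(t)=t\,\E[\bar g\,\tau_t\partial_xf]$. For $0<\eps<\frac12$, $T\geq1$ and $\omega\in\R$,
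\begin{equation}\label{keyA}
|\Psi(2T)|\leq C_0KT\|f\|_2\|g\|_2+CT^{\frac12+\eps}
\end{equation}
and
\begin{multline}\label{keyB}
\Big|\int_T^{2T}\!\!\int_{3T}^{4T}e^{-i\omega(s-s')}\Psi(s-s')\,ds\,ds'\Big|\\
\leq C_0KT\,\cN_f\cN_g+CT^{\frac32+\eps}\big(\cN_f+\cN_g+T^{\frac12}\big).
\end{multline}
The constant $C$ depends only on $V,f,g,\eps$.
\end{proposition}

\begin{proof}
\emph{Reductions.} For fixed $T$, the quantities $\Psi$, $\|\cdot\|_2$ and $\cN$ converge along the approximation of Lemma \ref{field}(ii). So we may assume that $V$ is regular. We may also assume that $T$ is large.

Put $L=T^\eps$ and $R=3T$. Cut off the weights in \eqref{obs} smoothly to $|z_j|\leq L$. This changes $f$, $g$ and $\partial_xf$ by $O(T^{-10})$ in $L^\infty$, which is harmless. After the cutoff, $\tau_sf$ and $\tau_sg$ are located in the region $|a-\frac s2|,|b-\frac s2|\leq L$. For $T\leq s\leq4T$ they are polynomials.

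\emph{The boost.} Let $\Lambda$ be the derivation on $\cA$ induced by $(a,b)\mapsto(pa,b/p)$ at $p=1$. It acts on the weights $\rho$, so $\Lambda f$ and $\Lambda g$ are bounded uniformly in $T$. We have $\Lambda\tau_s=\tau_s(\Lambda+s\partial_x)$. By translation invariance,
\begin{equation}\label{boost}
\E\Lambda(\tau_{s'}\bar g\,\tau_sf)=\Psi(s-s')+\E[\tau_{s'}\Lambda\bar g\;\tau_sf]+\E[\tau_{s'}\bar g\;\tau_s\Lambda f].
\end{equation}

By \eqref{lor}, $\E\Lambda\Phi=(\partial_p-\partial_q)\E\Phi(u^{p,q})$ at $p=q=1$. The symmetry $a\leftrightarrow b$ exchanges the two partial derivatives, and it preserves the norms $\|\cdot\|_2$ and $\cN$. So it suffices to estimate $\mathcal R(\Phi)$ and the last two terms of \eqref{boost}.

\emph{Proof of \eqref{keyB}.} Let
$$
G=\int_T^{2T}e^{i\omega s'}\tau_{s'}\bar g\,ds',\qquad F=\int_{3T}^{4T}e^{-i\omega s}\tau_sf\,ds .
$$
After integration, the last two terms of \eqref{boost} contribute $O(T(\cN_f+\cN_g))$.

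To bound $\mathcal R(GF)$, expand $GF$ in monomials and use \eqref{resp}. There is no contribution from $r>\frac s2+L$, since $S1=0$. We divide the remaining triples $(s',s,r)$ into four regions.

\emph{Region 1: $r<\frac{s'}2-L$.} Fix $s'$ and apply Lemma \ref{est}(iii) to $\Phi^+=\tau_{s'}\bar g\cdot F$. After integration in $s'$, the contribution is at most $CT^{3/2}\cN_f$.

\emph{Region 2: $|r-\frac{s'}2|\leq L$.} Fix $s'$ and a monomial $\Phi$ of $\tau_{s'}\bar g$. Its points divide the range of $r$ into boundedly many intervals. On each of them apply \eqref{gap}, with $\Phi^-=\Phi_{\leq r}$ and $\Phi^+=\Phi_{>r}F$. The total contribution is at most $CT\sqrt{TL}\,\cN_f$.

\emph{Region 3: $|r-\frac s2|\leq L$.} Fix $s$ and a monomial $\Phi$ of $\tau_sf$. Apply \eqref{gap} in the same way, with $\Phi^-=G\,\Phi_{\leq r}$ and $\Phi^+=\Phi_{>r}$. Since $\|G\|_\infty\leq CT$, the total contribution is at most $CT(\sqrt{TL}\,\cN_g+T\sqrt L)$.

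\emph{Region 4: $\frac{s'}2+L<r<\frac s2-L$.} This is the main term. It equals $\int_0^RQ_r(G_r,F_r)dr$, where $G_r$ is the part of the integral $G$ with $\frac{s'}2+L<r$, and $F_r$ is the part of $F$ with $\frac s2-L>r$. Note that $\|G_r\|_2\leq\cN_g$ and $\|G_r\|_\infty\leq CT$.

Set $\eta_s=\tau_sf-\E[\tau_sf\,|\,\cF_{s/2-L}]$. Integrating \eqref{mart} in $s$ gives
$$
\int_0^R\partial[F_r]_r(Y_r)\cdot dB_r=F-\E[F|\cF_0]-\int_{3T}^{4T}e^{-i\omega s}\eta_s\,ds .
$$
The variables $\eta_s$ are bounded and $\cF_{s/2+L}$-measurable. Two of them are therefore orthogonal when their indices differ by more than $4L$. Hence
$$
\Big(\int_0^R\|\partial[F_r]_r\|_2^2\,dr\Big)^{1/2}\leq\cN_f+C\sqrt{TL}.
$$
The reversed process gives the same bound for $G_r$, with $\cN_g$ in place of $\cN_f$. By Lemma \ref{est}(i) and the Cauchy--Schwarz inequality, Region 4 contributes at most
$$
\big(KR\,\cN_g+2\cN_g+CT^{3/2}\big)\big(\cN_f+C\sqrt{TL}\big).
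$$
Adding the four contributions proves \eqref{keyB}.

\emph{Proof of \eqref{keyA}.} Use the same regions for the single pair $s'=T$, $s=3T$. The last two terms of \eqref{boost} are $O(1)$. Regions 1--3 contribute $O(\sqrt{TL})$. By \eqref{gap} with $\ell=R$, Region 4 contributes at most $3KR\|f\|_2\|g\|_2+C\sqrt T$.
\end{proof}

\subsection{Regularity of the spectral measure}

\begin{proposition}\label{frost}
If $f\in\cA_\kappa^\pm$, then for $T\geq1$
\begin{equation}\label{fr}
m(T):=T\sup_\omega\nu_f\big([\omega-\tfrac1T,\omega+\tfrac1T]\big)\leq C\,T^{C_*K/\kappa}.
\end{equation}
Moreover,
\begin{equation}\label{ls}
\limsup_{|t|\to\infty}|c_f(t)|\leq\frac{C_*K}\kappa\|f\|_2^2 .
\end{equation}
\end{proposition}

\begin{proof}
Choose $\chi\in C_c^\infty$ equal to $1/k$ on the $P$-spectrum of $f$, and let $g=\chi(P)f\in\cA$. Then
$$
\Psi(t)=it\,c_f(t),\qquad\|g\|_2\leq\kappa^{-1}\|f\|_2,\qquad\cN_g\leq\kappa^{-1}\cN_f .
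$$
Since $c_f(-t)=\overline{c_f(t)}$, \eqref{ls} follows from \eqref{keyA}.

We turn to \eqref{fr}. By the spectral theorem,
$$
\cN_f(T)^2\leq\sup_\omega\int\min\Big(T,\frac2{|\omega'-\omega|}\Big)^2\nu_f(d\omega')\leq C_0\,T\,m(T).
$$
Let $v(t)=|t|\,\big(1-\big||t|-2\big|\big)_+$. The left side of \eqref{keyB} equals
$$
T^2\Big|\int_0^\infty v(t/T)e^{-i\omega t}c_f(t)dt\Big| .
$$
The integral over $t<0$ is the complex conjugate of the one over $t>0$. Thus, uniformly in $\omega$,
\begin{equation}\label{scale}
\Big|\int_\R v(t/T)e^{-i\omega t}c_f(t)\,dt\Big|\leq\frac{C_0K}\kappa\,m(T)+CT^{2\eps}.
\end{equation}
Here we absorbed a term $CT^\eps\sqrt{m(T)}$ using Young's inequality.

Put $w_T(t)=\int_0^Tv(t/s)\frac{ds}s$. We have $\int_0^\infty v(y)\frac{dy}y=1$, and $v$ is supported in $1\leq|t|\leq3$. So $w_T(t)=1$ for $0<|t|\leq T$. Integrate \eqref{scale} over the scales between $1$ and $T$. The scales below $1$ contribute $O(1)$, and we get
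\begin{equation}\label{sum}
\sup_\omega\Big|\int w_T(t)e^{-i\omega t}c_f(t)\,dt\Big|\leq\frac{C_0K}\kappa\int_1^Tm(s)\frac{ds}s+CT^{2\eps}.
\end{equation}

Multiplying the integrand by $(1-|t|/T)_+$ convolves this Fourier transform with the Fej\'er kernel, which is a probability density. The left side of \eqref{sum} is therefore at least
$$
\sup_\omega\int\Big(1-\frac{|t|}T\Big)_+e^{-i\omega t}c_f(t)\,dt\geq\tfrac12m(T).
$$
We arrive at
$$
m(T)\leq CT^{2\eps}+\delta\int_1^Tm(s)\frac{ds}s,\qquad\delta=\frac{C_*K}\kappa .
$$
Take $2\eps<\delta$ and apply Gronwall's inequality.
\end{proof}

\subsection{Tensor powers and conclusion}

Proposition \ref{frost} gives nothing when $\kappa\leq C_*K$. To reach low frequencies we apply it to $n$ independent copies of the field. Together they form the Gibbs evolution for the potential $V(z_1)+\dots+V(z_n)$ on $\R^{nd}$. This potential satisfies \eqref{hyp}, and its constant $K_n$ is at most $\sqrt n\,K$.

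If $f\in\cA_\kappa^\pm$, then $f^{\otimes n}$ belongs to the class $\cA^\pm_{n\kappa}$ of the product system, because spatial frequencies add. Its correlation function is $c_f^n$ and its spectral measure is $\nu_f^{*n}$. Set $\delta_n=C_*K/(\kappa\sqrt n)$. Proposition \ref{frost} gives
\begin{equation}\label{t1}
\sup_\omega\nu_f^{*n}\big([\omega-\tfrac1T,\omega+\tfrac1T]\big)\leq CT^{-1+\delta_n}
\end{equation}
and
\begin{equation}\label{t2}
\limsup_{|t|\to\infty}|c_f(t)|^n\leq\delta_n\|f\|_2^{2n}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
We use the standard passage from H\"older continuity of a measure to mean square decay of its Fourier transform (see \cite{L}). Majorize $1_{[-T,T]}$ by $2(1-|t|/2T)_+$. Then, by \eqref{t1},
$$
\int_{-T}^T|c_f|^{2n}dt\leq C_0\iint\frac{T\,\nu_f^{*n}(d\omega)\,\nu_f^{*n}(d\omega')}{1+T^2|\omega-\omega'|^2}\leq CT^{\delta_n}.\qedhere
$$
\end{proof}

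\begin{proof}[Proof of Theorem \ref{T2}]
We first show that, whenever $\E f=0$ and $\eta,\eps>0$,
\begin{equation}\label{sparse}
\big|\{|t|\leq T:\ |c_f(t)|>\eta\}\big|\leq C\,T^\eps .
\end{equation}
For $f\in\cA_\kappa^\pm$, this follows from \eqref{main} with $n$ large and Chebyshev's inequality. A general $f$ of mean zero can be approximated in $L^2$ by $f_++f_-$, with $f_\pm\in\cA_\kappa^\pm$ and $\kappa$ small. We have $c_{f_++f_-}=c_{f_+}+c_{f_-}$, and this function approximates $c_f$ uniformly in $t$. So \eqref{sparse} holds in general.

Let $(f_i)$ be a dense sequence of functions of mean zero. The sets
$$
J_j=\Big\{t:\ \max_{i\leq j}|c_{f_i}(t)|>\tfrac1j\Big\}
$$
increase with $j$. By \eqref{sparse} there are $T_j\uparrow\infty$ such that $|J_j\cap[-T,T]|\leq T^{1/j}$ for $T\geq T_j$. Put
$$
J=\bigcup_jJ_j\cap\{|t|\geq T_j\}.
$$
If $T_j\leq T<T_{j+1}$, then $J\cap[-T,T]\subset J_j$. So $J$ has the required size. Each $c_{f_i}$ tends to zero off $J$, and \eqref{mix} follows by density and polarization.

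Finally, let $f\in\cA_\kappa^\pm$ and choose $n$ with $\delta_n\leq\frac12$. By \eqref{t1},
$$
\nu_f([\omega-r,\omega+r])^n\leq\nu_f^{*n}([n\omega-nr,n\omega+nr])\leq Cr^{1/2}.
$$
So $\nu_f$ is H\"older continuous and vanishes on sets of dimension zero. The vectors whose spectral measure vanishes on a given Borel set form a closed subspace. This gives the conclusion for every $f$ of mean zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
For $f\in\cA_\kappa^\pm$, \eqref{all} follows from \eqref{t2}. It extends to orthogonal sums $f_++f_-$, and then by density to the range of $1_{|P|>\kappa}$.

Suppose $\tau_{t_j}f\to f$. The same holds for $1_{|P|>\kappa}f$, which must vanish because $\vartheta(\kappa)<1$. Since $\kappa>0$ is arbitrary, $f$ is constant.
\end{proof}

\noindent{\bf Remark.}
The exceptional set comes from the term $K\sqrt R$ in Lemma \ref{est}(i). This is the size of the force $\nabla V(u)$ integrated along a characteristic of length $R\sim T$. It makes our bound on the response of the same order $T$ as the factor gained from the boost. If the right side of \eqref{keyA} could be replaced by $o(T)$, then \eqref{mix} would hold with $J$ empty. We have not been able to do this.

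\begin{thebibliography}{KMV}

\bibitem[AD]{AD} D. Ampelogiannis and B. Doyon, \emph{Long-time dynamics in quantum spin lattices: ergodicity and hydrodynamic projections at all frequencies and wavelengths}, arXiv:2112.12747.

\bibitem[B1]{B1} J. Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and invariant measures}, Comm. Math. Phys. 166 (1994).

\bibitem[B2]{B2} J. Bourgain, \emph{Invariant measures for NLS in infinite volume}, Comm. Math. Phys. 210 (2000).

\bibitem[BB1]{BB1} J. Bourgain and A. Bulut, \emph{Gibbs measure evolution in radial nonlinear wave and Schr\"odinger equations on the ball}, C. R. Math. Acad. Sci. Paris 350 (2012).

\bibitem[BB2]{BB2} J. Bourgain and A. Bulut, \emph{Invariant Gibbs measure evolution for the radial nonlinear wave equation on the 3d ball}, J. Funct. Anal. 266 (2014).

\bibitem[BLS]{BLS} B. Bringmann, J. L\"uhrmann and G. Staffilani, \emph{The wave maps equation and Brownian paths}, Comm. Math. Phys. 405 (2024).

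\bibitem[BS]{BS} B. Bringmann and G. Staffilani, \emph{Invariant Gibbs measures for the one-dimensional quintic nonlinear Schr\"odinger equation in infinite volume}, arXiv:2505.22478.

\bibitem[BT]{BT} N. Burq and N. Tzvetkov, \emph{Random data Cauchy theory for supercritical wave equations II: a global existence result}, Invent. Math. 173 (2008).

\bibitem[KdV]{KdV} \emph{Mixing of the white noise KdV flow on the line}, preprint, arXiv:2612.17147.

\bibitem[KMV]{KMV} R. Killip, J. Murphy and M. Visan, \emph{Invariance of white noise for KdV on the line}, Invent. Math. 222 (2020).

\bibitem[L]{L} Y. Last, \emph{Quantum dynamics and decompositions of singular continuous spectra}, J. Funct. Anal. 142 (1996).

\bibitem[M]{M} H. P. McKean, \emph{Statistical mechanics of nonlinear wave equations 3. Metric transitivity for hyperbolic sine-Gordon}, J. Stat. Phys. 79 (1995).

\bibitem[MV]{MV} H. P. McKean and K. L. Vaninsky, \emph{Statistical mechanics of nonlinear wave equations}, in: Trends and Perspectives in Applied Mathematics, Springer, 1994.

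\bibitem[MW]{MW} N. D. Mermin and H. Wagner, \emph{Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models}, Phys. Rev. Lett. 17 (1966).

\bibitem[Mo]{Mo} E. Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. 78 (1981).

\bibitem[OY]{OY} N. O'Connell and M. Yor, \emph{Brownian analogues of Burke's theorem}, Stochastic Process. Appl. 96 (2001).

\bibitem[RS]{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics IV}, Academic Press, 1978, Chapter XIII.

\bibitem[X]{X} S. Xu, \emph{Invariant Gibbs measure for 3D NLW in infinite volume}, arXiv:1405.3856.

\end{thebibliography}
\end{document}
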